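\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\partial}
\newcommand{\Frac}{\operatorname{Frac}}

\title{Optimal prolongation bounds for the consistency\\ of differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A differential kernel of length $r$, in $n$ unknowns and $m$ commuting derivations, has a regular realization as soon as it has a sufficiently long prolongation. Gustavson and Le\'on S\'anchez bounded the least sufficient length $T^n_{r,m}$ by a function of Ackermannian growth and asked whether their bound is exact. We determine the order of magnitude of this length for every $m\geq2$:
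\[
\Big(\frac{nr}{6m^3}\Big)^{2^{m-2}}\leq T^n_{r,m}\leq(160\,nr)^{2^{m-2}}.
\]
For two derivations we find the exact value, $T^n_{r,2}=(n+1)r$. The upper bounds rest on an inequality showing that, in generic coordinates, a single obstruction to prolongation accounts for a large loss of transcendence degree. The lower bounds come from explicit linear systems.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the number of prolongations needed to decide whether a system of algebraic partial differential equations has a solution in some differential field. Consider, over $\Q(z_1,z_2)$ with $\dd_i=\dd/\dd z_i$, the system
\begin{equation}\label{example}
\dd_2u=0,\qquad \dd_1u=\dd_2v,\qquad \dd_1v=3z_2^2.
\end{equation}
These equations and their first derivatives can be solved as algebraic equations in the derivatives of $u$ and $v$. A contradiction appears only at order three, where we get $6=\dd_2^2\dd_1v=\dd_1^2\dd_2u=0$. We want to know how late such a contradiction can appear.

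The question is made precise by \emph{differential kernels}. A kernel of length $r$ is an algebraic candidate for the derivatives of order at most $r$ of a solution, and a \emph{regular realization} is a tuple in a differential field that has these derivatives. One writes $T^n_{r,m}$ for the least length of a prolongation that guarantees a regular realization, for kernels of length $r$ in $n$ unknowns and $m$ derivations. The definitions are recalled in Section~\ref{prelim}. No restriction is placed on the number or the degrees of the equations.

Lando \cite{Lando} showed that $T^n_{r,1}=r$. The finiteness of $T^n_{r,m}$ in general is due to Pierce \cite{Pierce}, and his argument was made effective in \cite{FL,LO}. The best bound we know of in the literature is that of Gustavson and Le\'on S\'anchez \cite{GL}, who proved that $T^n_{r,m}\leq C^n_{r,m}$ for a number $C^n_{r,m}$ obtained by iterating the Ackermann function. They showed that $T^1_{r,2}=C^1_{r,2}=2r$, and they asked whether the two numbers always agree \cite[\S3]{GL}. For linear equations, doubly exponential bounds for Janet bases were obtained by Chistov and Grigoriev \cite{CG}.

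We show in Theorem~\ref{main} that, for each fixed $m\geq 2$, the number $T^n_{r,m}$ lies between two positive constant multiples of
\[
(nr)^{2^{m-2}},
\]
uniformly in $n$ and $r$. We also show that $T^n_{r,2}=(n+1)r$, so that \eqref{example} is an extremal system. Since $C^n_{r,2}=2^nr$, the question of \cite{GL} has a negative answer.

Our method does not use antichains of leaders. Instead, we prolong a kernel freely in one direction at a time, using the theory of a single derivation. Doing so may destroy compatibility with the other derivations. Each such failure costs transcendence degree, which bounds the number of failures; a dimension count of this general kind appears in \cite[Lemma~3.3]{GKO}. The new ingredient is Theorem~\ref{drop} of Section~\ref{generic}: after a generic nonlinear change of the independent variables, one failure costs a whole box of algebraically independent elements. In Section~\ref{upper} we deduce the upper bounds from this. In Section~\ref{lower} we construct linear systems showing that the exponent is optimal, and in Section~\ref{applications} we record the consequences for the effective differential Nullstellensatz and for B\'ezout-type estimates.

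\section{Differential kernels and preliminaries}\label{prelim}

Let $K$ be a field of characteristic zero with commuting derivations $\dd_1,\dots,\dd_m$. For $\xi\in\N^m$ put $\deg\xi=\xi_1+\dots+\xi_m$ and $\dd^\xi=\dd_1^{\xi_1}\cdots\dd_m^{\xi_m}$. We write $e_i$ for the $i$-th unit vector, $\leq$ for the product order, and $\binom{\xi}{\beta}=\prod_l\binom{\xi_l}{\beta_l}$, which is zero unless $\beta\leq\xi$. Let
\[
A=K\{x_1,\dots,x_n\},\qquad A_s=K[\dd^\xi x_j:\deg\xi\leq s,\ 1\leq j\leq n].
\]

A \emph{differential kernel} of length $s$ is a field $K(a_j^\xi:\deg\xi\leq s,\ 1\leq j\leq n)$ such that each $\dd_i$ extends to a derivation of $K(a_j^\xi:\deg\xi<s)$ into it with $a_j^\xi\mapsto a_j^{\xi+e_i}$. We identify a kernel with the ideal of algebraic relations among its generators. The definitions of \cite[\S2]{GL} then take the following form.

\begin{definition}
A \emph{kernel of length $s$} is a prime ideal $Q_s$ of $A_s$ with $\dd_i(Q_s\cap A_{s-1})\subseteq Q_s$ for all $i$. For $r\leq s$ it is a \emph{prolongation} of the kernel $Q_r=Q_s\cap A_r$. The kernel $Q_r$ has a \emph{regular realization} if $Q_r=\mathfrak P\cap A_r$ for some prime differential ideal $\mathfrak P$ of $A$.

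The number $T^n_{r,m}$ is the least $s\geq r$ such that, over every $K$, each kernel of length $r$ with a prolongation of length $s$ has a regular realization.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $n,r\geq1$.
\begin{enumerate}
\item $T^n_{r,2}=(n+1)r$.
\item For every $m\geq2$,
\[
\Big(\frac{nr}{6m^3}\Big)^{2^{m-2}}\leq T^n_{r,m}\leq 2^{-\binom{m+1}{2}}\big(80\,n(r+1)\big)^{2^{m-2}}.
\]
\item For fixed $n\geq 1$ and $r\geq4$, we have $\log_2\log_2T^n_{r,m}=m+O(m^{2/3})$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

Let us compare this with the values of $C^n_{r,m}$ computed in \cite[\S5]{GL}.
\begin{enumerate}
\item For $m=2$, the bound $2^nr$ is replaced by the exact value $(n+1)r$.
\item For $m=3$, one has $C^1_{r,3}=3(2^r-1)$, and $C^n_{r,3}$ is the $n$-th iterate of this function of $r$. We obtain $T^n_{r,3}\leq100\,n^2(r+1)^2$, which is optimal up to a constant factor.
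\item In general, $C^1_{r,m}\geq\operatorname{Ack}(m,r-2)$ for $r\geq2$, where $\operatorname{Ack}$ is the Ackermann function. Our bound is a polynomial in $n$ and $r$ of the least possible degree in each variable.
\end{enumerate}

\begin{remark}\
\begin{enumerate}
\item We do not determine the exact value for $m\geq3$. The bases of the two powers in Theorem~\ref{main}(2) differ by a factor $O(m^3)$.
\item The theorem of \cite{GL} also says that some truncation of the \emph{given} prolongation has a principal realization, and this is used there to bound the characteristic sets of all components of a system. Our realization of $Q_r$ need not specialize to the given prolongation, and we make no claim about that application.
\end{enumerate}
\end{remark}

\section{On prolongations in generic coordinates}\label{generic}

In this section we prove the inequality on which the upper bounds depend. Throughout, $m\geq2$.

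\subsection{Generic coordinates}

Let $Z_k^\xi$, for $1\leq k\leq m$ and $0\neq\xi\in\N^m$, be new indeterminates. One should think of them as the derivatives of a generic change of the independent variables. Put
\[
F=K(Z_k^\xi:1\leq k\leq m,\ \xi\neq0),\qquad R=F\otimes_KA,\qquad R_s=F\otimes_KA_s.
\]
Since $R$ is a localization of a polynomial ring over $A$, a derivation of $R$ can be specified by its restriction to $A$ and its values on the $Z_k^\xi$. Define $D_1,\dots,D_m$ by
\[
D_if=\sum_{k=1}^mZ_k^{e_i}\,\dd_kf\quad(f\in A),\qquad D_iZ_k^\xi=Z_k^{\xi+e_i}.
\]
These derivations commute. This is clear on the $Z_k^\xi$, and for $f\in A$ the expression
\[
D_iD_lf=\sum_kZ_k^{e_i+e_l}\dd_kf+\sum_{k,k'}Z_k^{e_i}Z_{k'}^{e_l}\dd_k\dd_{k'}f
\]
is symmetric in $i$ and $l$.

Set $y_j^\xi=D^\xi x_j$. This is an $F$-linear combination of the derivatives of $x_j$ of order at most $\deg\xi$, whose terms of top order are given by a symmetric power of the invertible matrix $(Z_k^{e_i})$. Hence $R_s$ is the polynomial ring over $F$ in the $y_j^\xi$ with $\deg\xi\leq s$.

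We next define derivations $\delta_i^\beta$ of $R$, for $1\leq i\leq m$ and $\beta\in\mathbb Z^m$. Put $\delta_i^0=D_i$, and put $\delta_i^\beta=0$ if $\beta$ has a negative entry. For $0\neq\beta\in\N^m$ put
\[
\delta_i^\beta f=0\quad(f\in A),\qquad \delta_i^\beta Z_k^\xi=\binom{\xi}{\beta}Z_k^{\xi-\beta+e_i}.
\]
This is the usual action on jets of the vector field $(z^\beta/\beta!)\,\dd/\dd z_i$. Each $\delta_i^\beta$ maps $F$ into $F$, and each element of $R$ is killed by all but finitely many of them.

\begin{lemma}\label{commute}
For all $i$, $\beta$ and $\mu\in\N^m$,
\begin{equation}\label{leibniz}
\delta_i^\beta D^\mu=\sum_{0\leq\lambda\leq\mu}\binom{\mu}{\lambda}D^{\mu-\lambda}\delta_i^{\beta-\lambda}.
\end{equation}
In particular, $\delta_i^\beta y_j^\mu=\binom{\mu}{\beta}y_j^{\mu-\beta+e_i}$ for $\beta\in\N^m$.
\end{lemma}

\begin{proof}
By induction on $\deg\mu$, it suffices to check that $[\delta_i^\beta,D_l]=\delta_i^{\beta-e_l}$. We may assume that $0\neq\beta\in\N^m$. On $f\in A$, both sides give $D_if$ if $\beta=e_l$ and zero otherwise. On $Z_k^\xi$ the identity is Pascal's rule. For the last assertion, apply \eqref{leibniz} to $x_j$; only the term $\lambda=\beta$ survives.
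\end{proof}

\begin{lemma}\label{start}
Let $Q_s$ be a kernel of length $s$. For $k\leq s$ put $Q_k=Q_s\cap A_k$ and $P_k=F\otimes_KQ_k$. Then $P_k$ is a prime ideal of $R_k$ with $P_k\cap A_k=Q_k$ and $P_s\cap R_k=P_k$. Moreover, $\delta_i^\beta P_{k-1}\subseteq P_k$ for all $i$, $\beta$ and $1\leq k\leq s$.
\end{lemma}

\begin{proof}
The first statements hold because $F$ is a purely transcendental extension of $K$. For the last one, $D_iQ_{k-1}\subseteq P_k$ by the definition of a kernel, and $\delta_i^\beta Q_{k-1}=0$ for $\beta\neq0$.
\end{proof}

\subsection{Prolonging in one direction}

A \emph{shape} is a finite, nonempty, downward closed subset $\Lambda$ of $\N^m$. We put
\[
\Lambda^-=\{\xi\in\N^m:\xi+e_m\in\Lambda\},\qquad\Lambda^\infty=\Lambda+\N e_m,
\]
and for $\Gamma\subseteq\N^m$ we write $R[\Gamma]=F[y_j^\xi:\xi\in\Gamma,\ 1\leq j\leq n]$. An \emph{ordinary kernel} on $\Lambda$ is a prime ideal $P$ of $R[\Lambda]$ with $D_m(P\cap R[\Lambda^-])\subseteq P$. Given such a $P$, let $S=R[\Lambda]\setminus P$, let $J$ be the ideal of $R[\Lambda^\infty]$ generated by $\bigcup_{k\geq0}D_m^kP$, and set
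\[
P^\infty=\{f\in R[\Lambda^\infty]:sf\in J\text{ for some }s\in S\}.
\]
The next lemma is the classical construction of a principal realization for one derivation \cite[Propositions~1 and~3]{Lando}. We include the proof because we need its last assertion.

\begin{lemma}\label{ordinary}
The ideal $P^\infty$ is prime and stable under $D_m$, and $P^\infty\cap R[\Lambda]=P$. The ring $S^{-1}(R[\Lambda^\infty]/P^\infty)$ is a polynomial ring over the field $E=\Frac(R[\Lambda]/P)$.
\end{lemma}

\begin{proof}
Let $E^-$ be the subfield of $E$ generated by the image of $R[\Lambda^-]$, so that $D_m$ induces a derivation $E^-\to E$. Call $y_j^\xi$ a top variable if $\xi\in\Lambda\setminus\Lambda^-$. Choose a set $U$ of top variables giving a transcendence basis of $E$ over $E^-$, and form the polynomial ring $B=E[u^{(k)}:u\in U,\ k\geq1]$. In characteristic zero, the derivation $E^-\to E$ extends to a derivation of $B$ with $u\mapsto u^{(1)}$ and $u^{(k)}\mapsto u^{(k+1)}$. The map $R[\Lambda]\to E$ then extends to a differential homomorphism $R[\Lambda^\infty]\to B$, which induces a homomorphism of $E$-algebras
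\[
\phi:S^{-1}(R[\Lambda^\infty]/J)\longrightarrow B.
\]

Let $B_0$ be the $E$-subalgebra of the source generated by the $D_m^ku$, for $u\in U$ and $k\geq1$. Let $v\notin U$ be a top variable. Clearing denominators in its minimal polynomial over $E^-(U)$ gives $f\in P\cap R[\Lambda^-][U,v]$ with $\dd f/\dd v\in S$. Since $D_mf\in J$, we get $D_mv\in B_0$. Thus $D_mE\subseteq B_0$, so $B_0$ is stable under $D_m$ and is the whole source. As $\phi(D_m^ku)=u^{(k)}$, the map $\phi$ is an isomorphism. All the assertions follow.
\end{proof}

\begin{lemma}\label{compatible}
Let $P$ be an ordinary kernel on $\Lambda$, and let $\Lambda'\subseteq\Lambda$ be a shape. Then $P'=P\cap R[\Lambda']$ is an ordinary kernel on $\Lambda'$, and $(P')^\infty\subseteq P^\infty$. If also $\Lambda'+e_i\subseteq\Lambda$, then the following hold.
\begin{enumerate}
\item If $D_iP'\subseteq P$, then $D_i(P')^\infty\subseteq P^\infty$.
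\item If $\delta_i^\beta P'\subseteq P$ for all $\beta$, then $\delta_i^\beta(P')^\infty\subseteq P^\infty$ for all $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
That $P'$ is an ordinary kernel is immediate. Define $S'$ and $J'$ from $P'$ as above. Then $S'\subseteq S$ and $J'\subseteq J$, so $(P')^\infty\subseteq P^\infty$.

Let $\delta=D_i$ in case (1) and $\delta=\delta_i^\beta$ in case (2). By Lemma~\ref{commute}, $\delta$ maps $R[(\Lambda')^\infty]$ into $R[\Lambda^\infty]$ and each $D_m^kP'$ into $J$. Hence $\delta J'\subseteq J$. If $sf\in J'$ with $s\in S'$, then $s^2\delta f=s\,\delta(sf)-sf\,\delta s\in J$, and so $\delta f\in P^\infty$.
\end{proof}

\subsection{The loss of transcendence degree}

For a tuple $w$ of $m$ positive integers, the \emph{box} $w$ is the shape $\{\xi:\xi_l<w_l\text{ for all }l\}$. We write $R(w)$ for the corresponding ring, a polynomial ring over $F$ in $nw_1\cdots w_m$ variables. If $w_i\geq2$, then $\delta_i^\beta R(w-e_i)\subseteq R(w)$ by Lemma~\ref{commute}.

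\begin{definition}
Let $I$ be a prime ideal of a ring $R[\Gamma]$ containing $R(w)$. We write $\dim(I,w)$ for the transcendence degree of $R(w)/(I\cap R(w))$ over $F$. If $w_i\geq2$, we say that $I$ is
\begin{itemize}
\item \emph{$i$-closed on $w$} if $D_i(I\cap R(w-e_i))\subseteq I$;
\item \emph{$i$-covariant on $w$} if $\delta_i^\beta(I\cap R(w-e_i))\subseteq I$ for all $\beta$.
\end{itemize}
\end{definition}

An $i$-covariant ideal is $i$-closed. Both properties depend only on $I\cap R(w)$, and both pass to smaller boxes.

We now come to the key result. Its proof differentiates with respect to a generic choice of coordinates. That device is familiar from the Borel invariance of generic initial ideals \cite{Galligo} and from the Grauert--M\"ulich theorem \cite[Chapter~II]{OSS}, although neither result is used here.

\begin{theorem}\label{drop}
Let $i<m$, and let $\Lambda'\subseteq\Lambda$ be shapes with $\Lambda'+e_i\subseteq\Lambda$. Let $P$ be an ordinary kernel on $\Lambda$, let $P'=P\cap R[\Lambda']$, and assume that $\delta_i^\beta P'\subseteq P$ for all $\beta$. Put $I=P^\infty$ and $I'=(P')^\infty$.

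Let $w\leq w'$ be boxes with all sides at least $2$, such that $w_l=w'_l$ for $l\leq i$ and $R(w'-e_i)\subseteq R[(\Lambda')^\infty]$. Suppose that $I$ is $l$-closed on $w'$ for every $l>i$, but is not $i$-covariant on $w$. Then
\[
\dim(I',w'-e_i)\geq\dim(I,w'-e_i)+\prod_{l>i}(w'_l-w_l+1).
\]
\end{theorem}

\begin{proof}
Let $M=\{\mu\in\N^m:\mu\leq w'-w\}$, so that $|M|$ is the product in the statement. Since $I$ is $l$-closed on $w'$ for $l>i$, induction on $\deg\mu$ gives
\begin{equation}\label{translate}
D^\mu(I\cap R(w))\subseteq I\qquad\text{for all }\mu\in M.
\end{equation}
Choose $g\in I\cap R(w-e_i)$ such that $\delta_i^\beta g\notin I$ for some $\beta$. There are only finitely many such $\beta$, and we take the lexicographically largest. For $\mu\in M$ put $g_\mu=D^\mu g$, an element of $I\cap R(w'-e_i)$.

\medskip
\noindent{\bf Claim.} The determinant of the matrix $(\delta_i^{\beta+\nu}g_\mu)_{\nu,\mu\in M}$ is not in $I$.

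\smallskip
\noindent{\it Proof of Claim.} By \eqref{leibniz},
\[
\delta_i^{\beta+\nu}g_\mu=\sum_{0\leq\lambda\leq\mu}\binom{\mu}{\lambda}D^{\mu-\lambda}\delta_i^{\beta+\nu-\lambda}g.
\]
Suppose that $\nu\geq_{\rm lex}\mu$. If $\lambda\leq\mu$ and $\lambda\neq\nu$, then $\beta+\nu-\lambda>_{\rm lex}\beta$. Hence $\delta_i^{\beta+\nu-\lambda}g\in I\cap R(w)$, and the corresponding term is in $I$ by \eqref{translate}. So, modulo $I$, the entry is zero if $\nu>_{\rm lex}\mu$ and equals $\delta_i^\beta g$ if $\nu=\mu$. The matrix is therefore triangular modulo $I$, with nonzero diagonal. This proves the claim.

\medskip
Let $\Omega=\Frac(R[\Lambda^\infty]/I)$, and let $B$ be the localization of $R[(\Lambda')^\infty]/I'$ at $R[\Lambda']\setminus P'$. By Lemma~\ref{ordinary}, $B$ is a polynomial ring over a field $E'\supseteq F$. Since $I'\subseteq I$ and $I\cap R[\Lambda']=P'$, there is a natural homomorphism $\psi:B\to\Omega$. By Lemma~\ref{compatible}(2), each $\delta_i^{\beta+\nu}$ induces a derivation $B\to\Omega$, where $\Omega$ is a $B$-module through $\psi$.

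Let $d=\dim(I,w'-e_i)$, and choose $t_1,\dots,t_d\in R(w'-e_i)$ algebraically independent over $F$ modulo $I$. The images of the $t_k$ and the $g_\mu$ lie in a subring $B_1$ of $B$ generated over $E'$ by finitely many of the variables. The localization $\mathcal O$ of $B_1$ at the prime ideal $B_1\cap\ker\psi$ is a regular local ring. It contains the field $F(t_1,\dots,t_d)$, and its maximal ideal $\mathfrak q$ contains the $g_\mu$.

Our derivations induce $\mathcal O/\mathfrak q$-linear maps $\mathfrak q/\mathfrak q^2\to\Omega$. By the claim, the $g_\mu$ are linearly independent in $\mathfrak q/\mathfrak q^2$. The associated graded ring of $\mathcal O$ is the symmetric algebra of $\mathfrak q/\mathfrak q^2$. Hence the $g_\mu$ are algebraically independent over every subfield of $\mathcal O$, as one sees from the terms of lowest degree in a putative relation. Thus the $t_k$ and the $g_\mu$ are $d+|M|$ elements of $R(w'-e_i)$ that are algebraically independent over $F$ modulo $I'$.
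\end{proof}

\section{On the existence of regular realizations}\label{upper}

In this section we prove the upper bounds of Theorem~\ref{main}. Fix a kernel $Q_r$ of length $r\geq1$. The letter $N$ will denote an integer greater than $r$. Note that $A_r\subseteq R(w)$ whenever all sides of $w$ are greater than $r$.

\begin{definition}
Let $0\leq p\leq m$, and let $w$ be a box with all sides greater than $r$. A \emph{$p$-admissible prime on $w$} is a prime ideal $P$ of $R(w)$ with $P\cap A_r=Q_r$ that is $i$-closed on $w$ for all $i$ and $i$-covariant on $w$ for all $i\leq p$.
\end{definition}

Define integers $\kappa_i$ by
\begin{equation}\label{kappa}
\kappa_1=r+1,\qquad\kappa_{i+1}=5n\prod_{l=1}^{i}\Big(2^{\binom l2}\kappa_l\Big).
\end{equation}
For $0\leq p\leq m$ we consider the following condition.
\begin{enumerate}
\item[$(H_p)$] For every $N$, there is a $p$-admissible prime on $(\kappa_1,\dots,\kappa_p,N,\dots,N)$.
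\end{enumerate}
A long prolongation of $Q_r$ will give $(H_m)$, and we will descend from there to $(H_0)$.

\begin{lemma}\label{finish}
If $(H_0)$ holds, then $Q_r$ has a regular realization.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $R$ generated by all $D^\xi q$ with $q\in Q_r$. For $f\in A$, each $\dd_kf$ is an $F$-linear combination of the $D_if$. Hence $J\cap A$ is a differential ideal of $A$.

An expression of $f\in J\cap A_r$ in terms of the generators of $J$ takes place in $R(N,\dots,N)$ for large $N$. For large $N$, a $0$-admissible prime on this box also contains the finitely many generators that occur. It therefore contains $f$, and so $f\in Q_r$.

Thus $J\cap A$ contains $Q_r$ and is disjoint from the multiplicative set $A_r\setminus Q_r$. Some minimal prime $\mathfrak P$ over $J\cap A$ is then disjoint from this set too. In characteristic zero, minimal primes over a differential ideal are differential, and $\mathfrak P\cap A_r=Q_r$.
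\end{proof}

\begin{proposition}\label{step}
Let $0\leq p<m$. Suppose that for every $N$ there is a $p$-admissible prime on the box
\[
(\kappa_2,\dots,\kappa_{p+1},\underbrace{N,\dots,N}_{m-p-1},\kappa_1).
\]
Then $(H_p)$ holds.
\end{proposition}

\begin{proof}
Fix $N$. We define boxes $w^1\leq\dots\leq w^m$ by
\[
w^1=(\kappa_1,\dots,\kappa_p,N,\dots,N),\qquad
w^{i+1}_l=\begin{cases}w^i_l&\text{if }l\leq i,\\ 2^{l-i}w^i_l&\text{if }l>i.\end{cases}
\]
Put $W=w^m$. Then $W_l=2^{\binom l2}w^1_l$, and $w^i_l=W_l$ for $l\leq i$. Define $b=(b_1,\dots,b_{m-1})$ by
\[
b_i=\begin{cases}5nW_1\cdots W_i&\text{if }i\leq p,\\ 2nW_1\cdots W_m&\text{if }p<i<m.\end{cases}
\]
By \eqref{kappa}, $b_i=\kappa_{i+1}$ for $i\leq p$. So the hypothesis gives a $p$-admissible prime $P$ on $(b,\kappa_1)$.

For each tuple $a\leq b$ of $m-1$ positive integers, $P\cap R(a,\kappa_1)$ is an ordinary kernel. Put
\[
I_a=\big(P\cap R(a,\kappa_1)\big)^\infty.
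\]
By Lemma~\ref{compatible}, $a'\leq a$ implies $I_{a'}\subseteq I_a$. Suppose that $a_l\geq W_l$ for all $l<m$, so that the ambient ring of $I_a$ contains $R(W)$. We call a direction $i<m$ \emph{bad} for $a$ in either of the following cases:
\begin{itemize}
\item $i\leq p$, and $I_a$ is not $i$-covariant on $w^i$;
\item $i>p$, and $I_a$ is not $i$-closed on $w^i$.
\end{itemize}

Now start from $a=b$. As long as $a_l>W_l$ for all $l<m$ and some direction is bad for $a$, replace $a$ by $a-e_i$, where $i$ is the \emph{largest} bad direction.

\medskip
\noindent{\bf Claim.} For each $i<m$, fewer than $b_i-W_i$ steps are made in direction $i$.

\smallskip
\noindent{\it Proof of Claim.} Put $d_i(a)=\dim(I_a,w^{i+1}-e_i)$. The ideals $I_a$ shrink along the process, so $d_i$ never decreases. Moreover,
\begin{equation}\label{range}
0\leq d_i(a)<n\,W_1\cdots W_i\prod_{l>i}w^{i+1}_l.
\end{equation}
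Consider a step from $a$ to $a-e_i$.

Suppose first that $i\leq p$. No direction $l$ with $i<l<m$ is bad, and $w^l\geq w^{i+1}$ for such $l$, so $I_a$ is $l$-closed on $w^{i+1}$. The same holds for $l=m$ by Lemma~\ref{ordinary}. Since $P$ is $i$-covariant, Theorem~\ref{drop} applies to the shapes $(a-e_i,\kappa_1)$ and $(a,\kappa_1)$, with $w=w^i$ and $w'=w^{i+1}$. It yields
\[
d_i(a-e_i)-d_i(a)\geq\prod_{l>i}(1-2^{i-l})\,w^{i+1}_l\geq\frac14\prod_{l>i}w^{i+1}_l,
\]
because $\prod_{k\geq1}(1-2^{-k})\geq\frac12(1-\frac14-\frac18-\cdots)=\frac14$. By \eqref{range}, the number of steps in direction $i$ is less than $4nW_1\cdots W_i\leq b_i-W_i$.

Suppose now that $i>p$. There is $g\in I_a\cap R(w^i-e_i)$ with $D_ig\notin I_a$. By Lemma~\ref{compatible}(1), $g\notin I_{a-e_i}$. So the prime ideals cut out on $R(w^{i+1}-e_i)$ by $I_{a-e_i}\subseteq I_a$ are distinct, and $d_i(a-e_i)>d_i(a)$. By \eqref{range}, the number of steps in direction $i$ is less than $nW_1\cdots W_m\leq b_i-W_i$. This proves the claim.

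\medskip
By the claim, the inequalities $a_l>W_l$ hold throughout. The process therefore ends at a tuple $a$ with no bad direction. Since $w^1\leq w^i$ for all $i$, the ideal $I_a$ is then $i$-closed on $w^1$ for all $i$, and $i$-covariant on $w^1$ for $i\leq p$. Finally, $I_a\cap A_r=P\cap A_r=Q_r$ by Lemma~\ref{ordinary}. Hence $I_a\cap R(w^1)$ is a $p$-admissible prime on $w^1$.
\end{proof}

\begin{remark}\label{permute}
A permutation $\pi$ of $\{1,\dots,m\}$ acts on $\N^m$ by permuting coordinates. The $A$-automorphism $Z_k^\xi\mapsto Z_k^{\pi\xi}$ of $R$ sends $y_j^\xi$ to $y_j^{\pi\xi}$ and conjugates $\delta_i^\beta$ to $\delta_{\pi(i)}^{\pi\beta}$. We may therefore relabel the directions freely. Moving the first direction to the last place turns $(H_{p+1})$ into the hypothesis of Proposition~\ref{step}. Thus $(H_{p+1})$ implies $(H_p)$.
\end{remark}

We can now conclude.

\begin{theorem}\label{general}
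For $m\geq2$,
\[
T^n_{r,m}\leq\sum_{i=1}^m(\kappa_i-1)\leq2^{-\binom{m+1}2}\big(80\,n(r+1)\big)^{2^{m-2}}.
\]
\end{theorem}

\begin{proof}
Let $s=\sum_i(\kappa_i-1)$ and $\kappa=(\kappa_1,\dots,\kappa_m)$, and suppose that $Q_r$ has a prolongation $Q_s$. We have $R(\kappa)\subseteq R_s$ and $R(\kappa-e_i)\subseteq R_{s-1}$. By Lemma~\ref{start}, $P_s\cap R(\kappa)$ is an $m$-admissible prime on $\kappa$. So $(H_m)$ holds. Remark~\ref{permute} gives $(H_0)$, and Lemma~\ref{finish} gives a regular realization.

For the second inequality, \eqref{kappa} shows that $\kappa_2=5n(r+1)$ and that $\kappa_{i+1}=2^{\binom i2}\kappa_i^2$ for $i\geq2$. By induction,
\[
\kappa_i=2^{-\binom{i+1}2-1}\big(80\,n(r+1)\big)^{2^{i-2}}\qquad(i\geq2).
\]
Since $\kappa_{i+1}\geq2\kappa_i$ for all $i$, we have $s\leq2\kappa_m$.
\end{proof}

For two derivations, using triangles in place of boxes in the first step avoids all loss.

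\begin{theorem}\label{two}
$T^n_{r,2}\leq(n+1)r$.
\end{theorem}

\begin{proof}
Suppose that $Q_r$ has a prolongation of length $(n+1)r$. For $0\leq k\leq(n+1)r$, the ideal $P_k$ of Lemma~\ref{start} is an ordinary kernel on the shape $\Lambda_k=\{\xi:\deg\xi\leq k\}$. Put $I_k=P_k^\infty$, and note that $\Lambda_k^\infty=\{\xi:\xi_1\leq k\}$.

Fix $N$, let $M=nrN$, and put $w=(r+1,N)$ and $w'=(r+1,N+M)$. Suppose that none of the $nr+1$ ideals $I_k$ with $r\leq k\leq(n+1)r$ is $1$-covariant on $w$. Each of them is stable under $D_2$. So Theorem~\ref{drop}, applied with $i=1$ to $\Lambda_{k-1}\subseteq\Lambda_k$, gives
\[
\dim(I_{k-1},w'-e_1)\geq\dim(I_k,w'-e_1)+M+1\qquad(r\leq k\leq(n+1)r).
\]
Adding these inequalities, we obtain
\[
\dim(I_{r-1},w'-e_1)>(nr+1)M=nr(N+M).
\]
This is impossible, as $R(w'-e_1)$ has only $nr(N+M)$ variables.

Hence some $I_k$ with $k\geq r$ is $1$-covariant on $w$, and then $I_k\cap R(w)$ is a $0$-admissible prime on $(\kappa_1,N)$. Such a prime exists for every $N$. After exchanging the two directions, Proposition~\ref{step} with $p=0$ gives $(H_0)$, and Lemma~\ref{finish} completes the proof.
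\end{proof}

\section{On the optimality of the bounds}\label{lower}

In this section we prove the lower bounds of Theorem~\ref{main}. We work over $K=\Q(z_1,\dots,z_m)$ with $\dd_i=\dd/\dd z_i$, and we put $K_0=\Q(z_1,z_2)$.

\subsection{A long kernel, and the case $m=2$}

Fix $N\geq2$. Let $t_1,\dots,t_{N-1}$ be differential indeterminates over $(K_0,\dd_1,\dd_2)$, and put $t_0=0$ and $t_N=z_2^N$.

\begin{lemma}\label{long}
There is a kernel $Q$ of length $N-1$ over $K_0$ that contains $\dd_1t_j-\dd_2t_{j+1}$ for $0\leq j<N$.
\end{lemma}

\begin{proof}
Let $0\leq d\leq N-2$. The polynomials $\dd^\xi(\dd_1t_j-\dd_2t_{j+1})$ with $\deg\xi=d$ are affine-linear in the derivatives of order exactly $d+1$. A linear relation among their linear parts amounts to forms $p_0,\dots,p_{N-1}\in K_0[X,Y]$ of degree $d$ with $Xp_j=Yp_{j-1}$ for $1\leq j<N$. Then $X^{N-1}p_{N-1}=Y^{N-1}p_0$. Since $d<N-1$, this forces $p_0=0$, and so all the $p_j$ vanish.

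The polynomials for a given $d$ thus define a nonempty affine subspace, and different values of $d$ involve disjoint sets of variables. Hence together they generate a prime ideal $Q$, and the elements of $Q$ of order at most $N-2$ form the ideal generated by the polynomials with $d\leq N-3$. So $Q$ is a kernel.
\end{proof}

Make $\mathcal A=K\otimes_{K_0}K_0\{t_1,\dots,t_{N-1}\}$ into a ring with $m$ commuting derivations by letting $\dd_3,\dots,\dd_m$ kill the second factor. Let $\mathcal A_s$ consist of its elements of order at most $s$. Then $\mathcal Q=K\otimes_{K_0}Q$ is a prime ideal of $\mathcal A_{N-1}$, and
\begin{equation}\label{stable}
\dd_i(\mathcal Q\cap\mathcal A_{N-2})\subseteq\mathcal Q\qquad(1\leq i\leq m).
\end{equation}
For $2\leq k\leq m$, let $V_k\subseteq\mathcal A_0$ be the $\Q[z_3,\dots,z_k]$-span of $t_1,\dots,t_N$. A \emph{virtual solution} of a system of differential equations over $K$ is a substitution of elements of $V_m$ for the unknowns that sends each equation into $\mathcal Q$.

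\begin{lemma}\label{virtual}
Suppose that a system of order at most $r$, in at most $n$ unknowns, has a virtual solution but has no solution in any differential field extension of $K$. Then $T^n_{r,m}\geq N$.
\end{lemma}

\begin{proof}
We may assume that $r\leq N-1$. The virtual solution, with unused unknowns sent to zero, defines a differential homomorphism $A\to\mathcal A$ that maps each $A_s$ into $\mathcal A_s$. By \eqref{stable}, the preimage of $\mathcal Q$ in $A_{N-1}$ is a kernel. Its truncation to length $r$ contains the system, so it has no regular realization.
\end{proof}

Let $(\sigma,\tau)$ be one of the pairs of commuting operators $(\dd_1,\dd_2),(\dd_3,1),\dots,(\dd_m,1)$. A \emph{link} of type $(\sigma,\tau)$ and length $b$ is an equation
\[
\sigma^bu=\tau^bv,
\]
where $u$ and $v$ are $\Q[z_3,\dots,z_m]$-linear combinations of $z_2^N$ and the unknowns. Suppose that the unknowns have been given values in $V_m$. A \emph{chain} for the link is then a sequence $u_0,\dots,u_b$ in $V_m$, going from the value of $u$ to the value of $v$, with $\sigma u_j-\tau u_{j+1}\in\mathcal Q$ for all $j<b$. If $b<N$ and there is a chain, then by \eqref{stable}
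\[
\sigma^bu_0-\tau^bu_b=\sum_{j=0}^{b-1}\sigma^{b-1-j}\tau^j(\sigma u_j-\tau u_{j+1})\in\mathcal Q,
\]
so the values are a virtual solution of the link.

A link of length $b'+b''$ can be \emph{cut}, with the help of a new unknown $w$, into the two links $\sigma^{b'}u=\tau^{b'}w$ and $\sigma^{b''}w=\tau^{b''}v$. These imply the original link. A chain for the original link gives a value for $w$ and chains for both pieces.

All our systems derive from the single link
\begin{equation}\label{false}
\dd_1^N(0)=\dd_2^N(z_2^N).
\end{equation}
It is false, since it reads $0=N!$, and yet it has the chain $t_0,\dots,t_N$ in $V_2$.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Take $N=(n+1)r$, and cut \eqref{false} into $n+1$ links of length $r$, using $n$ unknowns. Lemma~\ref{virtual} gives $T^n_{r,2}\geq(n+1)r$. The reverse inequality is Theorem~\ref{two}.
\end{proof}

\subsection{The case $m>2$}

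We now use each further derivation to replace a link by links of roughly the square root of its length. Repeated squaring is the idea behind the examples of Mayr and Meyer \cite{MM}. Here the use of nonconstant coefficients allows a single derivation to perform each squaring.

We need Taylor's formula. In a differential ring containing $K$, an element $w$ satisfies $\dd_k^bw=0$ if and only if $w=\sum_{j<b}w_jz_k^j$ with $\dd_kw_j=0$. In that case
\begin{equation}\label{taylor}
w_j=\sum_{i<b-j}\frac{(-z_k)^i}{i!\,j!}\,\dd_k^{i+j}w.
\end{equation}
We then call $w$ a polynomial in $z_k$ of degree less than $b$.

Let $m\geq3$, and let $c$ be a positive integer. Define
\[
c_m=c,\qquad c_{k-1}=c_k(c_k+1)\quad(3\leq k\leq m),\qquad b_k=mc_k,
\]
and take $N=b_2$. Thus $N\geq c^{2^{m-2}}$ and $N>b_m=mc$.

\begin{lemma}\label{squaring}
For $2\leq k\leq m$ there is a system $\Sigma_k$ in $\binom{k-1}2$ unknowns with the following properties.
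\begin{enumerate}
\item It consists of equations of the form $\dd_lw=0$ and of fewer than $2m$ links of length $b_k$, with coefficients in $\Q[z_3,\dots,z_k]$. The types of these links are among $(\dd_1,\dd_2),(\dd_3,1),\dots,(\dd_k,1)$, and each type occurs at most $m$ times.
\item It has no solution in a differential field extension of $K$.
\item The unknowns can be given values in $V_k$ for which the equations $\dd_lw=0$ hold and every link has a chain in $V_k$. If $k\geq3$, these values are polynomials in $z_k$ of degree less than $b_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma_2$ be \eqref{false}. Suppose that $k\geq3$ and that $\Sigma_{k-1}$ has been constructed. Write $z=z_k$, $q=c_k$ and $b=b_k=mq$, so that $b_{k-1}=b(q+1)$.

To form $\Sigma_k$, we keep the equations $\dd_lw=0$ of $\Sigma_{k-1}$ and add $\dd_kw=0$ for each unknown $w$ of $\Sigma_{k-1}$. We then treat each of the $k-2$ types $(\sigma,\tau)$ allowed in $\Sigma_{k-1}$ as follows. List the links of this type as $\sigma^{b_{k-1}}u^{(l)}=\tau^{b_{k-1}}v^{(l)}$ for $0\leq l<m$, padding the list with $u^{(l)}=v^{(l)}=0$. Put
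\[
u=\sum_{l<m}z^lu^{(l)},\qquad v=\sum_{l<m}z^lv^{(l)}.
\]
Introduce one new unknown $w$, and replace the listed links by the two links
\begin{equation}\label{gadget}
\sigma^b(u+z^mw)=\tau^b(w+z^bv),\qquad\dd_k^bw=0.
\end{equation}
There are $k-2$ new unknowns and $2(k-2)$ links in all, and (1) holds. Note that $\sigma$ and $\tau$ commute with $\dd_k$ and with multiplication by $z$.

For (2), suppose that $\Sigma_k$ has a solution. Then $u$ and $v$ are polynomials in $z$ of degree less than $m$, with coefficients $u^{(l)}$ and $v^{(l)}$. Also $w=\sum_{j=1}^qz^{m(j-1)}w_j$, where the $w_j$ are polynomials in $z$ of degree less than $m$. Put $w_0=u$ and $w_{q+1}=v$. The first link in \eqref{gadget} reads
\[
\sum_{j=0}^qz^{mj}\big(\sigma^bw_j-\tau^bw_{j+1}\big)=0.
\]
Comparing coefficients gives $\sigma^bw_j=\tau^bw_{j+1}$ for $0\leq j\leq q$, and hence $\sigma^{b(q+1)}u=\tau^{b(q+1)}v$. Comparing coefficients once more gives all the listed links. We have obtained a solution of $\Sigma_{k-1}$, a contradiction.

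For (3), keep the values of the old unknowns; they lie in $V_{k-1}$, so they are killed by $\dd_k$. Let $(u^{(l)}_j)_j$ be chains in $V_{k-1}$ for the listed links, and put $u_j=\sum_{l<m}z^lu^{(l)}_j$ for $0\leq j\leq b(q+1)$. Give $w$ the value $\sum_{j=1}^qz^{m(j-1)}u_{jb}$, which has degree less than $b$ in $z$. Then the sequences
\[
\Big(\sum_{j=0}^qz^{mj}u_{jb+i}\Big)_{0\leq i\leq b}\qquad\text{and}\qquad\big(\dd_k^iw\big)_{0\leq i\leq b}
\]
are chains in $V_k$ for the two links in \eqref{gadget}.
\end{proof}

The system $\Sigma_m$ has fewer than $m^2/2$ unknowns, and its links have length $mc$. It remains to trade order against the number of unknowns.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
The upper bound is Theorem~\ref{general}. For $m=2$ the lower bound follows from part (1), so let $m\geq3$. We may assume that $nr\geq3m^3$, as otherwise the lower bound is less than $1$. Take
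\[
c=\Big\lfloor\frac{nr}{3m^3}\Big\rfloor\geq\frac{nr}{6m^3},\qquad b=mc.
\]
Since $N\geq c^{2^{m-2}}$, it suffices to produce a system as in Lemma~\ref{virtual}.

\medskip
\noindent\underline{Case 1.} Suppose that $n\geq m^2$. Cut each link of $\Sigma_m$ into $\lceil b/r\rceil$ links of length at most $r$. The resulting system has order at most $r$, has a virtual solution, and has no solution. Its number of unknowns is less than
\[
\frac{m^2}2+\frac{2mb}r\leq\frac n2+\frac{2n}{3m}\leq n.
\]

\noindent\underline{Case 2.} Suppose that $n<m^2$, and let $h=\lceil m^2/(2n)\rceil$. Divide the unknowns of $\Sigma_m$ into at most $n$ groups of size at most $h$. For each group $w_0,w_1,\dots$ introduce one unknown $x$ and the equation $\dd_m^{hb}x=0$. By \eqref{taylor}, there are linear differential operators $\Pi_l$ of order less than $hb$ such that every solution of this equation satisfies $x=\sum_{l<h}z_m^{lb}\,\Pi_lx$, with $\Pi_lx$ a polynomial in $z_m$ of degree less than $b$.

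Substitute $\Pi_lx$ for $w_l$ in $\Sigma_m$. The new system has no solution, because one would give a solution of $\Sigma_m$. It has the virtual solution $x=\sum_lz_m^{lb}w_l$, where the $w_l$ take the values given by Lemma~\ref{squaring}(3). Its order is at most
\[
(h+1)b\leq\Big(\frac{m^2}{2n}+2\Big)mc\leq\frac{5m^3c}{2n}\leq r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Theorem~\ref{general} gives $\log_2\log_2T^n_{r,m}\leq m+O(1)$. For the reverse inequality, let $j=\lceil4m^{2/3}\rceil$, and let $m$ be so large that $m'=m-j\geq3$. Carry out Lemma~\ref{squaring} with $m'$ in place of $m$ and with $c=2$, and cut all links of the final system into links of length one. This gives a system of order one, with fewer than $5m^2$ unknowns, that has a virtual solution in $V_{m'}$ and has no solution.

A polynomial of degree at most $3$ in $z_{m'+1},\dots,z_m$ has $\binom{j+3}3>5m^2$ coefficients. Take a single unknown $x$, and require all its fourth derivatives with respect to these variables to vanish. By Taylor's formula, $x$ is then such a polynomial, and its coefficients are given by linear differential operators of order at most $3$. Substitute distinct coefficients of $x$ for the unknowns of the system. As in Case 2 above, we obtain a system of order $4$ in one unknown that has a virtual solution and no solution. Lemma~\ref{virtual} now gives $T^n_{r,m}\geq2^{2^{m-j-2}}$ for all $n\geq1$ and $r\geq4$.
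\end{proof}

\section{Some applications}\label{applications}

We end with two known estimates that are expressed in terms of $T^n_{r,m}$. Throughout, $m\geq2$ and $\alpha_s=\binom{s+m}m\leq(s+1)^m$.

\subsection{Effective differential Nullstellensatz}

Let $B(m,n,r,d)$ be the least integer $B$ with the following property: whenever a set of differential polynomials in $n$ unknowns, of order at most $r$ and degree at most $d$, generates the unit differential ideal, its derivatives of order at most $B$ generate the unit ideal. By \cite[Theorem~3.4]{GKO}, in the form given in \cite[\S6.3]{GL},
\[
B(m,n,r,d)\leq(n\alpha_{T-1}d)^{2^{O(n^3\alpha_T^3)}},\qquad T=T^n_{r,m}.
\]
Substituting Theorem~\ref{main} gives a bound that is elementary in all four parameters.

\begin{corollary}
For $n,r,d\geq1$, with absolute implied constants,
\[
B(m,n,r,d)\leq(2d)^{2^{(2nr)^{O(m2^m)}}}\qquad\text{and}\qquad B(2,n,r,d)\leq(2d)^{2^{O(n^9r^6)}}.
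\]
\end{corollary}

\subsection{B\'ezout-type estimates}

Let $K$ be differentially closed, and let $V\subseteq K^n$ and $W\subseteq K^{n\alpha_r}$ be algebraic varieties. Let $X$ be the Zariski closure of the set of $v\in V$ whose tuple of derivatives of order at most $r$ lies in $W$. By \cite[\S4]{FL}, in the form given in \cite[\S6.4]{GL},
\[
\deg X\leq(\deg V)^{\alpha_{r-1}\alpha_{T'}(m+1)^{\ell-1}}(\deg W)^{\alpha_{T'-1}((m+1)^\ell-1)/m},
\]
where $T'=T^{n\alpha_{r-1}}_{1,m}$ and $\ell=\alpha_{r-1}\alpha_{T'-1}\dim V$. For fixed $m$, Theorem~\ref{main} bounds $T'$ by a polynomial in $n$ and $r$. This estimate for $\deg X$ is therefore doubly exponential in a polynomial in $n$ and $r$, for every fixed number of derivations.

\end{document}
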